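\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Symp}{Symp}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Non-linear families of diffeomorphisms of $\mathbb{CP}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


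\begin{abstract}
We prove that the fundamental group of the diffeomorphism group of $\CP^2$ surjects to $\Z_2$. Since $\pi_1(PU(3)) = \Z_3$, the analogue of the Smale conjecture is false for $\CP^2$, and the space of symplectic forms on $\CP^2$ in a fixed cohomology class is not contractible. In fact none of its components is simply-connected, and each has non-trivial homotopy groups in infinitely many degrees. We also prove that the identity component of $\Diff(\CP^2)$ does not have the homotopy type of any finite-dimensional Lie group. The proofs use a $KO$-theoretic degree of the families monopole map, which we compute in terms of Miyazawa's Real Seiberg--Witten invariant. The loop of diffeomorphisms comes from comparing the holomorphic and anti-holomorphic blowups of an involution on a homotopy $4$-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact smooth manifold, $\Diff(X)$ its diffeomorphism group with the $\mathcal{C}^\infty$-topology and $\Diff_0(X)$ the identity component. When $X$ has a preferred Riemannian metric, the {\em generalised Smale conjecture} for $X$ asserts that the inclusion $\Isom(X) \to \Diff(X)$ is a homotopy equivalence. This paper concerns $\CP^2$ with the Fubini--Study metric, whose isometry group is $PU(3) \rtimes \Z_2$. In this case the conjecture is equivalent to a basic uniqueness statement in symplectic topology. Let $\mathcal{S}$ be the space of symplectic forms on $\CP^2$ cohomologous to the Fubini--Study form. By theorems of Gromov \cite{gro} and Taubes \cite{tau}, the conjecture holds for $\CP^2$ if and only if $\mathcal{S}$ is contractible. We refer to \cite{sal,ms} for the problem of determining the topology of $\mathcal{S}$, and to \cite{don} for a geometric flow proposed by Donaldson as a way to study such spaces.

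Gauge theory has been used to find unexpected diffeomorphisms of $4$-manifolds since the work of Ruberman \cite{rub}, and much effort has gone into making the manifolds smaller. Baraglia and Tomlin \cite{bt} showed that the Torelli group of $2\CP^2 \# n \CPb$ is infinitely generated for $n \ge 10$. Their diffeomorphisms, like those of Ruberman, are produced using an indefinite connected summand. Smirnov \cite{smi} and Lin \cite{lin} used families Seiberg--Witten invariants to find non-contractible loops of symplectic forms, starting from embedded spheres of square $-1$ or $-2$. Neither kind of construction is available on $\CP^2$. For $S^4$, the Smale conjecture was disproved by Watanabe \cite{wat} using configuration space integrals. Very recently Kang--Park--Taniguchi \cite{kpt} found an exotic diffeomorphism of $S^4$, which they detect by an invariant that requires a spin structure. As far as we know, it has remained open whether $PU(3) \to \Diff_0(\CP^2)$ is a homotopy equivalence.

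Our first main result is that this map already fails to be surjective on fundamental groups. Recall that $\pi_1(PU(3)) \cong \Z_3$.

\begin{theorem}\label{thm:main1}
There is a surjective homomorphism $\nu : \pi_1( \Diff(\CP^2) ) \to \Z_2$. If $\nu(\ell) \neq 0$, then the smooth $\CP^2$-bundle over $S^2$ with clutching function $\ell$ admits no fibrewise metric of positive scalar curvature. In particular, the generalised Smale conjecture is false for $\CP^2$.
\end{theorem}

The space of self-homotopy equivalences of $\CP^2$ has fundamental group $\Z_3$ \cite{sas}. So on replacing $\ell$ by $\ell^3$ we get a smooth $\CP^2$-bundle over $S^2$ which is fibre homotopy trivial, but is not the projectivisation of a vector bundle.

Our second main result says that the failure is not confined to finitely many degrees, and cannot be repaired by replacing $PU(3)$ with another Lie group.

\begin{theorem}\label{thm:main2}
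The following hold.
\begin{itemize}
\item[(1)] $\pi_k( \Diff_0(\CP^2) , PU(3) ) \neq 0$ for infinitely many $k$.
\item[(2)] $H^*( \Diff_0(\CP^2) ; \Z_2)$ is infinite-dimensional. Hence $\Diff_0(\CP^2)$ is not homotopy equivalent to a finite CW complex or to a finite-dimensional Lie group.
\end{itemize}
\end{theorem}

These theorems have the following consequences for spaces of geometric structures.

\begin{corollary}\label{cor:symp}
Every path component of $\mathcal{S}$ has non-trivial fundamental group and has non-trivial homotopy groups in infinitely many degrees.
\end{corollary}

In particular no flow, Donaldson's included, can give a deformation retraction of a component of $\mathcal{S}$ to a point.

\begin{corollary}\label{cor:psc}
Let $\mathcal{R}$ be the space of metrics on $\CP^2$ of positive scalar, positive Ricci or positive sectional curvature. No path component of $\mathcal{R}$ is simply-connected. The component of the Fubini--Study metric has non-trivial homotopy groups in infinitely many degrees.
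\end{corollary}

For positive scalar curvature metrics on $S^4$, the statement corresponding to Corollary \ref{cor:psc} is \cite[Theorem 1.4]{kpt}. Our results concern the identity component of the diffeomorphism group. They do not decide whether $\CP^2$ has an exotic diffeomorphism, a question raised again in \cite{kpt}. We also do not know whether our loop is contractible in the homeomorphism group.

\subsection{Outline of the proofs}
We reverse orientation and work with $X = \CPb$, so that $b_+(X) = 0$. A finite-dimensional approximation of the monopole map of a family with fibre $X$ is then a fibre homotopy equivalence of sphere bundles. Its degree in real $K$-theory is a unit $\delta$ in the $KO$-ring of the base. Using Real spin$^c$-structures, we define $\delta$ also when the monodromy acts on $H^2(X;\Z)$ by $-1$. For a family over $S^2$ we set $\nu = w_2(\delta)$.

To obtain a family with $\nu \neq 0$ we start from a homotopy $4$-sphere $\Sigma$ with an involution $\sigma$, constructed by Miyazawa \cite{miy}, whose Real Seiberg--Witten invariant is $3$. Hughes--Kim--Miller \cite{hkm} proved that $\Sigma \# \CPb \cong X$. We compare two families over $\RP^2$ with this fibre:
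\begin{itemize}
\item[(1)] {\bf The family of an involution.} Blow up $\Sigma$ at a fixed point, using a complex structure for which $\sigma$ is anti-holomorphic. This gives an involution of $X$ and hence a flat bundle over $\RP^2$. For this family $w_2(\delta) \neq 0$, because $3 \not\equiv \pm 1 \; ({\rm mod} \; 8)$.
\item[(2)] {\bf The family of blowups.} Blow up $\Sigma$ at the same point using every orthogonal complex structure $\pm J$ compatible with the orientation. These are parametrised by $\RP^2$. A compactness argument shows that $\delta = 1$ for this family.
\end{itemize}
The key point is that the two families are isomorphic over $\RP^1$. This holds because the {\em holomorphic} blowup of $\sigma$ is a linear involution, as we show using elementary transformations of ruled surfaces. The two $2$-cells then fit together into a $2$-sphere on which $w_2(\delta) \neq 0$.

For Theorem \ref{thm:main2} we use an involution of the standard $4$-sphere from \cite{kpt}. Connected sums of many copies of it give involutions of $X$ whose flat bundles are linear over a large skeleton of $\RP^\infty$, but which $\delta$ shows are not linear over all of $\RP^\infty$.

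The fact that Miyazawa's invariant modulo $8$ is visible to a families Bauer--Furuta invariant was found by Kang--Park--Taniguchi \cite{kpt}, in the $Pin(2)$-equivariant theory of homology $4$-spheres. Proposition \ref{prop:inv} below is a counterpart of their formula which needs no spin structure.

\section{A $KO$-valued invariant of families}\label{sec:inv}

Throughout the paper $X = \CPb$. Every diffeomorphism of $X$ preserves orientation, and $\Diff(X) = \Diff(\CP^2)$. In this section $B$ is a finite connected CW complex.

\subsection{The $KO$-degree}
We recall the construction behind Sullivan's map $G/O \to BSO^{\otimes}$ \cite{sul}. Let $V,W \to B$ be real vector bundles of the same rank and let $f : S^V \to S^W$ be a fibrewise based map between their fibrewise one-point compactifications, of degree $\pm 1$ on each fibre. After adding the same bundle to $V$ and $W$, we can assume that $W$ is spin and has rank divisible by $8$. Stiefel--Whitney classes are fibre homotopy invariants, so $V$ is also spin. Choose orientations for which $f$ has degree $1$, choose spin structures, and let $U_V,U_W$ be the $KO$-theory Thom classes \cite{abs}. Then $f^* U_W = u \, U_V$ for a unique $u \in KO(B)$ of virtual rank $1$. A change of spin structure multiplies $u$ by a real line bundle. Let $L$ be the line bundle with $w_1(L) = w_1(u)$ and set
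\[
\delta(f) = uL \in KO(B).
\]
Since Thom classes are multiplicative, $\delta(f)$ is independent of all choices and is unchanged by suspension. It is invariant under fibrewise homotopy and natural under pullback. It equals $1$ if $f$ is a linear isomorphism.

Let $\lambda$ denote both the sign representation of $\Z_2$ and the associated line bundle on $\RP^k$. By \cite{ada}, the order of $\lambda - 1 \in KO(\RP^k)$ is a power of $2$ which tends to infinity with $k$.

\begin{lemma}\label{lem:burnside}
Let $V,W$ be isomorphic real representations of $\Z_2$ and $f : S^V \to S^W$ an equivariant based map of degree $\pm 1$. Suppose that the map on fixed point sets has degree $\pm m$, where $m \equiv 1 \; ({\rm mod} \; 4)$. Then the associated map $f_k$ of sphere bundles over $\RP^k$ satisfies
\[
\delta(f_k) = 1 + \frac{1-m}{2}(\lambda - 1).
\]
\end{lemma}
\begin{proof}
After suspending and composing with a linear isomorphism, we can assume that $V = W$ is a sum of eight copies of a representation and that $\deg f = 1$. Then $V$ has a Thom class $U$ in $KO_{\Z_2}$, and $f^*U = uU$ for some $u \in RO(\Z_2)$. The character of $u$ at a group element is the degree of $f$ on the fixed set of that element. This follows by restricting to the fixed set, since the Euler class of its normal space has non-zero character there. Hence $u = 1 + j(\lambda - 1)$ with $1 - 2j = \pm m$. Multiplication by $\lambda$ replaces $j$ by $1-j$, which reverses the sign of $1-2j$. So one of $u, \lambda u$ has $j = (1-m)/2$. This $j$ is even, so the corresponding class on $\RP^k$ has $w_1 = 0$ and equals $\delta(f_k)$.
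\end{proof}

\subsection{Real families}
Let $\s$ be a spin$^c$-structure on $X$ with $c(\s)^2 = -1$. The only other one is its conjugate $\overline{\s}$. The Dirac operator of $\s$ has index zero. By a {\em family} we mean a fibre bundle $E \to B$ with fibre $X$ and structure group $\Diff(X)$. Fibrewise metrics, forms and connections are smooth on the fibres and vary continuously over the base in the $\mathcal{C}^\infty$-topology.

\begin{definition}
A {\em Real family} consists of a family $E \to B$, a double cover $\widetilde{B} \to B$, and the following data on the pullback $\widetilde{E} \to \widetilde{B}$:
\begin{itemize}
\item[(1)] a spin$^c$-structure on the vertical tangent bundle, which restricts to $\s$ or $\overline{\s}$ on each fibre;
\item[(2)] an anti-linear isometric involution $I$ of the spinor bundles $S^{\pm}$, which covers the deck transformation $\iota$ of $\widetilde{E}$ and is compatible with Clifford multiplication $\rho$ by real $1$-forms.
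\end{itemize}
\end{definition}

An ordinary spin$^c$ family defines a Real family with trivial double cover, by placing the conjugate structure on the second sheet. Every Real family with trivial double cover has this form.

For a spin$^c$-connection $A$, let $F_A$ be half of the curvature of the determinant line, so that $F_{A+a} = F_A + da$. Define the quadratic map $q$ by $\rho(q(\psi)) = (\psi \psi^*)_0$. Given a metric $g$ and a {\em real} $1$-form $\theta$ on a closed spin$^c$ $4$-manifold, consider the equations
\begin{equation}\label{equ:sw}
(D_A + \rho(\theta))\psi = 0, \qquad F_A^+ = \kappa \, q(\psi),
\end{equation}
where $\kappa \ge 0$ is a constant. For $\kappa = 1$ and $\theta = 0$ these are the Seiberg--Witten equations. Perturbations of the Dirac operator by $1$-forms were used for transversality in \cite{fee}. The first equation gives $|D_A^2 \psi| \le C( |\nabla \theta| |\psi| + |\theta| |\nabla_A \psi|)$. Combining this with the Weitzenb\"ock formula, we find that every solution satisfies
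\begin{equation}\label{equ:weitz}
\Delta |\psi|^2 + \kappa |\psi|^4 \le h |\psi|^2, \qquad h = -\frac{s}{2} + C_0( |\theta|^2 + |\nabla \theta| ).
\end{equation}
Here $\Delta = d^*d$, $s$ is the scalar curvature and $C_0$ is a universal constant.

Now let $E$ be a Real family. Choose a fibrewise metric $g$ and a fibrewise real $1$-form $\theta$ on $E$, and pull them back to $\widetilde{E}$. Since $b_+(X) = 0$, the connections on a fibre with $F_A^+ = 0$ form a non-empty affine space. Using Hodge theory, a partition of unity and averaging, we can choose an $I$-invariant family $A_0$ of such connections. The monopole map is
\begin{gather*}
\mu = l + c : \ker( d^* |_{i\Omega^1} ) \oplus \Gamma(S^+) \to i\Omega^+ \oplus \Gamma(S^-), \\
l(a,\psi) = \big( d^+ a , (D_{A_0} + \rho(\theta))\psi \big), \qquad c(a,\psi) = \big( -q(\psi) , \rho(a)\psi \big),
\end{gather*}
taken fibrewise over $\widetilde{B}$ with the usual Sobolev completions. It commutes with the action of $S^1$ on spinors. It also commutes with the involution which acts by $I$ on spinors and by $-\iota^*$ on imaginary forms, so it descends to a map of real Hilbert bundles over $B$.

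By (\ref{equ:weitz}) and the maximum principle, $|\psi|$ is uniformly bounded on $\mu^{-1}(0)$. Elliptic bootstrapping then shows that $\mu^{-1}(0)$ is bounded. We can therefore apply finite-dimensional approximation \cite{bf}, in its version for families \cite{szy,bk}. Take a sufficiently large finite rank subbundle $W$ of the target, invariant under the symmetries, and put $V = l^{-1}(W)$. The projection of $\mu$ to $W$ has no zeros on a sphere bundle of large radius in $V$, and so defines a map $f : S^V \to S^W$ over $B$. Its stable class is unchanged by homotopies of the compact term $c$ during which the zeros remain bounded.

The operator $d^+$ is an isomorphism on coclosed $1$-forms and the Dirac operator has index zero. So on each fibre $f$ is an $S^1$-equivariant map between spheres of isomorphic representations $\R^r \oplus \C^n$, of degree $\pm 1$ on the fixed set. By localisation in $S^1$-equivariant cohomology, $f$ itself has degree $\pm 1$. We define
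\[
\delta(E) = \delta(f) \in KO(B).
\]
This class is natural under pullback of Real families. Any two choices of $(g,\theta,A_0)$ are joined by a path, so naturality over $B \times [0,1]$ shows that $\delta(E)$ is independent of these choices.

\begin{proposition}\label{prop:vanish}
Let $E$ be a Real family. Suppose that $g$ and $\theta$ can be chosen so that, on every fibre and for every $\kappa \ge 0$, all solutions of (\ref{equ:sw}) have $\psi = 0$. Then $\delta(E) = 1$. In particular, $\delta(E) = 1$ if $E$ admits a fibrewise metric of positive scalar curvature.
\end{proposition}
\begin{proof}
Let $t \in [0,1]$ and let $(a,\psi)$ be a zero of $l + tc$. Then $(A_0 + ta , \psi)$ solves (\ref{equ:sw}) with $\kappa = t^2$. So $\psi = 0$, and then $d^+ a = 0$ gives $a = 0$. Taking $t = 0$ shows that $l$ is injective, hence invertible. The homotopy $l + tc$ now shows that $f$ is stably homotopic to a linear isomorphism. For the last statement take $\theta = 0$ and integrate (\ref{equ:weitz}).
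\end{proof}

\subsection{Families over the $2$-sphere}
Let $E \to S^2$ be the family with clutching function $\ell \in \pi_1(\Diff(X))$. The automorphism group $Map(X,S^1)$ of $\s$ is homotopy equivalent to $S^1$. So $\s$ extends to a spin$^c$-structure on the vertical tangent bundle of $E$, and any two extensions differ by a line bundle pulled back from $S^2$. Choose an extension and set
\[
\nu(\ell) = \langle w_2( \delta(E) ) , [S^2] \rangle \in \Z_2.
\]

\begin{proposition}\label{prop:nu}
The map $\nu : \pi_1(\Diff(X)) \to \Z_2$ is a well-defined homomorphism. It vanishes on $\ell$ if $E$ admits a fibrewise metric of positive scalar curvature.
\end{proposition}
\begin{proof}
Naturality under the pinch map $S^2 \to S^2 \vee S^2$ shows that $\langle w_2(\delta) , [S^2] \rangle$ is additive for spin$^c$ families. Changing the extension by a line bundle $L$ amounts to adding the product family $X \times S^2$ with spin$^c$-structure $\s \otimes L$. This family carries the Fubini--Study metric, so it contributes zero by Proposition \ref{prop:vanish}. The same proposition gives the last statement.
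\end{proof}

\subsection{Involutions}
Let $\sigma$ be a smooth involution of $X$ equipped with a {\em Real structure}, that is, an anti-linear involutive lift $I$ to the spinor bundles of $\s$, compatible with Clifford multiplication. Then
\[
E_k(\sigma) = X \times_{\Z_2} S^k \to \RP^k
\]
is a Real family with double cover $S^k$. For an invariant metric and reference connection, the monopole map of $X$ has a $\Z_2$-equivariant finite-dimensional approximation $f : S^V \to S^W$. The fixed space of an anti-linear involution of $\C^n$ has real dimension $n$, and the Dirac index is zero, so $V \cong W$ as representations. Let $d(\sigma)$ be the absolute value of the degree of $f$ on the fixed set. It is odd, since it is congruent to $\deg f$ modulo $2$. Lemma \ref{lem:burnside} gives:

\begin{proposition}\label{prop:inv}
Let $m = \pm d(\sigma)$, with the sign chosen so that $m \equiv 1 \; ({\rm mod} \; 4)$. Then
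\[
\delta( E_k(\sigma) ) = 1 + \frac{1-m}{2}(\lambda - 1) \in KO(\RP^k).
\]
In particular, if $d(\sigma) = 3$ then $w_2( \delta(E_2(\sigma)) ) = w_1(\lambda)^2 \neq 0$.
\end{proposition}

The restriction of $f$ to the fixed set is the Real Bauer--Furuta invariant of $\sigma$, and $d(\sigma)$ is the degree invariant introduced by Miyazawa \cite{miy}. He defines it for the covering involution of the double cover $\Sigma(F)$ of $S^4$ branched along a $2$-knot or a projective plane $F$. For a projective plane with $\Sigma(F) \cong X$ he uses the spin$^c$-structure $\s$, which has a Real structure that is unique up to isomorphism. We write $d(F)$ for the invariant. Let $P \subset S^4$ be the standard projective plane with $\Sigma(P) = X$. Its covering involution is complex conjugation. We need the following results.

\begin{theorem}[Miyazawa \cite{miy}]\label{thm:miy}
The invariant $d$ has the following properties.
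\begin{itemize}
\item[(1)] If $F_1, \dots , F_n$ are $2$-knots whose branched double covers are integral homology spheres, then $d( P \# F_1 \# \cdots \# F_n ) = d(F_1) \cdots d(F_n)$.
\item[(2)] If $F$ is the $1$-roll spin of the $(-2,3,7)$-pretzel knot, then $d(F) = 3$.
\end{itemize}
\end{theorem}

\section{The family of blowups of a homotopy $4$-sphere}\label{sec:blowup}

Let $\Sigma$ be an oriented smooth homotopy $4$-sphere. Fix an oriented chart $\R^4 \subset \Sigma$ centred at a point $p$, and let $B_r$ be the open ball of radius $r$ in this chart. Let $Z \cong S^2$ be the space of orthogonal complex structures on $\R^4$ compatible with the orientation. For $J \in Z$, the blowup $\Sigma_J$ is obtained by replacing $\R^4$ with
\[
\{ (L,v) \; | \; L \subset \R^4 \text{ is a $J$-complex line}, \; v \in L \}.
\]
It is diffeomorphic to $\Sigma \# \CPb$. Since $J$ and $-J$ have the same complex lines, $\Sigma_{-J} = \Sigma_J$. So the blowups form a smooth fibre bundle
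\[
\mathcal{B}(\Sigma) \to Z/\{\pm 1\} = \RP^2.
\]
The purpose of this section is to prove the following vanishing result.

\begin{proposition}\label{prop:blowup}
Suppose that $\Sigma \# \CPb \cong X$. Then $\delta( \mathcal{B}(\Sigma) ) = 1$ for every structure of a Real family on $\mathcal{B}(\Sigma)$.
\end{proposition}

We do not assume that $\Sigma$ has a metric of positive scalar curvature. The next lemma is the substitute. Fix a metric $g$ on $\Sigma$ whose restriction to $B_1$ is round and $SO(4)$-invariant. Give $\Sigma$ its spin structure, with spin connection $A_\Sigma$.

\begin{lemma}\label{lem:generic}
There is a smooth real $1$-form $\theta$ on $\Sigma$, vanishing on $B_1$, such that for every $\kappa \ge 0$ all solutions of (\ref{equ:sw}) on $\Sigma$ have $\psi = 0$.
\end{lemma}
\begin{proof}
By rescaling $\psi$, it suffices to treat $\kappa = 0$ and $\kappa = 1$. Let $O$ be a non-empty open set whose closure is disjoint from that of $B_1$. Let $\Theta$ be a separable Banach space of smooth real $1$-forms, vanishing outside $O$, which is dense in the $L^2$ forms on $O$. For each of the two values of $\kappa$ consider the map
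\[
(\theta , a , \psi) \mapsto \big( d^+a - \kappa q(\psi) , \, (D_{A_\Sigma + a} + \rho(\theta))\psi \big),
\]
where $\theta \in \Theta$, $d^*a = 0$ and $\psi \neq 0$. We claim that its derivative is surjective at each zero. By gauge invariance, the image of the derivative is unchanged if we allow variations of $a$ which are not coclosed.

Let $(\omega,\chi)$ be $L^2$-orthogonal to the image. Varying $a$ and $\psi$ gives equations of the form
\begin{equation}\label{equ:coker}
d^* \omega = b(\psi,\chi), \qquad (D_{A_\Sigma + a} + \rho(\theta))^* \chi = C \kappa \, \rho(\omega)\psi,
\end{equation}
where $b$ is a pointwise bilinear map and $C$ is a non-zero constant. In particular $\omega$ and $\chi$ are smooth. By unique continuation \cite{aro}, $\psi$ is nowhere zero on some non-empty open set $O' \subseteq O$. At each point of $O'$ the map $\xi \mapsto \rho(\xi)\psi$ is a real isomorphism from $T^*\Sigma$ to $S^-$. So varying $\theta$ shows that $\chi = 0$ on $O'$.

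If $\kappa = 0$, unique continuation gives $\chi = 0$. Then $\omega$ is harmonic and hence zero. If $\kappa = 1$, the second equation of (\ref{equ:coker}) shows that $\omega = 0$ on $O'$. Differentiating (\ref{equ:coker}), we see that $v = (\omega,\chi)$ satisfies $|\nabla^*\nabla v| \le C'( |v| + |\nabla v| )$. So $v = 0$, again by \cite{aro}. This proves the claim.

By the Sard--Smale theorem we can choose $\theta$ so that, for both values of $\kappa$, the solutions $(a,\psi)$ with $d^*a = 0$ and $\psi \neq 0$ form a manifold of dimension equal to the index, which is zero. The circle acts freely on this manifold, so it is empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blowup}]
Fix $J_0 \in Z$ and let $H = U(2) \rtimes \Z_2 \subset SO(4)$ be the stabiliser of $\pm J_0$, so that $\RP^2 = SO(4)/H$. For small $\epsilon > 0$, the $J_0$-blowup of $B_1$ has an $H$-invariant metric of positive scalar curvature which equals $g$ on $B_1 \setminus B_\epsilon$. Such a metric is given by the Gromov--Lawson connected sum with the Fubini--Study metric \cite{gl}, performed equivariantly \cite{bb}. Translating it by $SO(4)$ and extending by $g$, we get a fibrewise metric $g_\epsilon$ on $\mathcal{B}(\Sigma)$. Let $\theta$ be as in Lemma \ref{lem:generic}, regarded as a form on each fibre. We will show that $(g_\epsilon , \theta)$ satisfies the hypothesis of Proposition \ref{prop:vanish} when $\epsilon$ is small.

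Suppose not. Then there are $\epsilon_n \to 0$, $J_n \in Z$, $\kappa_n \ge 0$ and solutions $(A_n,\psi_n)$ of (\ref{equ:sw}) on $(\Sigma_{J_n} , g_{\epsilon_n})$ with $\psi_n \neq 0$. Rescaling $\psi_n$ and $\kappa_n$, we can assume that $\max |\psi_n| = 1$.

\noindent {\bf Uniform bounds.} The function $h$ in (\ref{equ:weitz}) is negative on the blowup of $B_1$, and on $\Sigma \setminus B_1$ it does not depend on $n$. At a point $x_n$ where $|\psi_n| = 1$, inequality (\ref{equ:weitz}) gives $\kappa_n \le h(x_n)$. Hence $x_n \in \Sigma \setminus B_1$ and $\kappa_n$ is bounded. After passing to a subsequence, $x_n \to x$ and $\kappa_n \to \kappa$. Integrating (\ref{equ:weitz}) gives
\[
\kappa_n \int |\psi_n|^4 \le \int_{\Sigma \setminus B_1} |h|,
\]
so $F_{A_n}^+ = \kappa_n q(\psi_n)$ is bounded in $L^2$. The difference $\| F^-_{A_n} \|_{L^2}^2 - \| F^+_{A_n} \|_{L^2}^2$ is determined by $c(\s)^2$. Therefore $F_{A_n}$ is bounded in $L^2$.

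\noindent {\bf Passing to a limit.} Fix $r > 0$. For large $n$, the contractible manifold $\Sigma \setminus B_r$ with the metric $g$ is part of $\Sigma_{J_n}$. Over it we identify the spin$^c$-structure with that of $\Sigma$ and write $A_n = A_\Sigma + a_n$. In Coulomb gauge with the Neumann boundary condition, $a_n$ is bounded in $L^2_1$. Since $\psi_n$ and $d^+a_n$ are bounded in $L^\infty$, elliptic bootstrapping bounds all derivatives of $(a_n,\psi_n)$ on compact subsets of the interior. Letting $r \to 0$, a diagonal argument gives a subsequence which converges, after gauge transformations, to a smooth solution $(A_\Sigma + a , \psi)$ of (\ref{equ:sw}) on $\Sigma \setminus \{p\}$. It satisfies $|\psi| \le 1$, $|\psi(x)| = 1$ and $da \in L^2$.

\noindent {\bf Removing the singularity.} There are cutoff functions $\beta_r$, vanishing near $p$ and equal to $1$ outside $B_r$, with $\| d\beta_r \|_{L^2} \to 0$ as $r \to 0$. They show that the $L^2$ form $da$ is weakly closed on all of $\Sigma$. So $da = da'$ for a coclosed form $a' \in L^2_1(\Sigma)$. Since $d^+a' = \kappa q(\psi)$ is bounded, $a'$ is continuous, and it is smooth away from $p$. The closed form $a - a'$ on $\Sigma \setminus \{p\}$ is exact, so after a gauge transformation $a = a'$. The same cutoff functions show that the bounded spinor $\psi$ solves the first equation of (\ref{equ:sw}) weakly on $\Sigma$. By elliptic regularity $(A_\Sigma + a , \psi)$ is a smooth solution on $\Sigma$ with $\psi \neq 0$. This contradicts Lemma \ref{lem:generic}.
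\end{proof}

\section{A non-linear loop of diffeomorphisms}\label{sec:loop}

\subsection{Holomorphic blowups of involutions}
Let $\sigma$ be an involution of a closed oriented $4$-manifold $M$ whose fixed set is a connected surface. Around a fixed point, choose an oriented chart $\C^2 \subset M$ in which $\sigma(z,w) = (-z,w)$. Then $\sigma$ lifts to the complex blowup of $M$ at the origin. We call the result the {\em holomorphic blowup} of $(M,\sigma)$.

Its equivariant diffeomorphism type depends on neither the point nor the chart. Indeed, by uniqueness of equivariant tubular neighbourhoods and connectedness of the fixed set, any two such charts are related near the origin by an equivariant diffeomorphism of $M$, possibly after composing one of them with complex conjugation. Complex conjugation lifts to the blowup.

Let $K$ be the $(-2,3,7)$-pretzel knot and let $F_m \subset S^4$ be its $m$-twist $1$-roll spin \cite{lit}. Let $\sigma_m$ be the covering involution of $\Sigma(F_m)$. Besides Theorem \ref{thm:miy}, which gives $d(F_0) = 3$, we use two facts about these knots.
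\begin{itemize}
\item[(1)] By construction, $(S^4,F_m)$ is the union of a mapping torus of the knotted arc of $K$ and a copy of $(\CP^1 \times D^2 , \{0,\infty\} \times D^2)$. Adding a twist amounts to regluing the second piece by the map $(z,w) \mapsto (w^{\pm 1} z , w)$ of $\CP^1 \times S^1$.
\item[(2)] The knot $F_{18}$ is smoothly unknotted. This is an observation of Teragaito, based on the fact that $18$-surgery on $K$ is a lens space. See \cite[proof of Corollary 1.2]{hkm}.
\end{itemize}

The next lemma is an equivariant form of the fact that a blowup undoes a Gluck twist \cite{mel}. The diffeomorphism $\Sigma(F_0) \# \CPb \cong X$ is due to Hughes--Kim--Miller \cite{hkm}. What we need in addition is the statement about the involution.

\begin{lemma}\label{lem:linear}
The holomorphic blowup of $(\Sigma(F_0) , \sigma_0)$ is diffeomorphic to $X$, and its involution is smoothly isotopic to the identity. In particular $\Sigma(F_0)$ is a homotopy sphere.
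\end{lemma}
\begin{proof}
Over the piece $\CP^1 \times D^2$, the branched covering is $(z,w) \mapsto (z^2,w)$ and the involution is $(z,w) \mapsto (-z,w)$. We can assume that the complex orientation of this piece is the ambient one. The map $(z,w) \mapsto (w^2 z , w)$ lifts to $\gamma(z,w) = (wz,w)$. So by (1), $(\Sigma(F_{m+2}) , \sigma_{m+2})$ is obtained from $(\Sigma(F_m) , \sigma_m)$ by regluing $\CP^1 \times D^2$ using $\gamma^{\pm 1}$.

The formula for $\gamma$ defines a bimeromorphic map of $\CP^1 \times D^2$, an elementary transformation. It blows up the point $(\infty,0)$ and contracts the proper transform of $\CP^1 \times \{0\}$ to the point $(0,0)$. Thus $\gamma$ extends to a biholomorphism from the blowup of $\CP^1 \times D^2$ at $(\infty,0)$ to the blowup at $(0,0)$, and this extension commutes with the involution. It follows that the holomorphic blowup of $\Sigma(F_m)$ at one of these two fixed points is equivariantly diffeomorphic to the holomorphic blowup of $\Sigma(F_{m+2})$ at the other.

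The choice of fixed point is immaterial, so we can repeat this nine times. We find that $\Sigma(F_0)$ and $\Sigma(F_{18})$ have the same holomorphic blowup. By (2), $\Sigma(F_{18})$ is $S^4 = \C^2 \cup \{ \infty \}$ with the involution $(z,w) \mapsto (-z,w)$. Its blowup at the origin is $X$, and the involution belongs to the lift of the circle action $(z,w) \mapsto (e^{it}z , w)$.
\end{proof}

\subsection{Comparison of the two families}
From now on write $(\Sigma,\sigma) = (\Sigma(F_0),\sigma_0)$. Form the family $\mathcal{B}(\Sigma)$ using a chart in which $\sigma = {\rm diag}(-1,-1,1,1)$. Then $\sigma$ acts on $Z$ by $J \mapsto \sigma J \sigma$. This is the rotation by $\pi$ about the axis through $\pm J_0$, where $J_0$ is the standard complex structure. Moreover $\sigma$ lifts to an automorphism of the bundle $\mathcal{B}(\Sigma)$, given on the fibres by diffeomorphisms
\[
\sigma_J : \Sigma_J \to \Sigma_{\sigma J \sigma}.
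\]
The involution $\sigma_{J_0}$ of $\Sigma_{J_0}$ is the holomorphic blowup of $\sigma$.

Choose $J_1$ on the equator of $Z$, so that $\sigma J_1 \sigma = -J_1$. Then $\tau = \sigma_{J_1}$ is an involution of $\Sigma_{J_1} \cong X$. In suitable $J_1$-complex coordinates $\sigma$ is complex conjugation. Hence $(\Sigma_{J_1} , \tau)$ is the equivariant connected sum of $(\Sigma,\sigma)$ with $\CPb$, the latter carrying complex conjugation. In other words $\tau$ is the covering involution of $\Sigma( P \# F_0 )$, and Theorem \ref{thm:miy} gives
\begin{equation}\label{equ:three}
d(\tau) = 3.
\end{equation}

\begin{lemma}\label{lem:monodromy}
The families $E_2(\tau)$ and $\mathcal{B}(\Sigma)$ have isomorphic restrictions to $\RP^1$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the quarter circle in $Z$ from $J_1$ to $J_0$. Its image $\alpha'$ under $\sigma$ runs from $-J_1$ to $J_0$. So $\alpha$ followed by the reverse of $\alpha'$ projects to a line $\RP^1 \subset \RP^2$. Trivialise $\mathcal{B}(\Sigma)$ along $\alpha$ and let $T : \Sigma_{J_1} \to \Sigma_{J_0}$ be the resulting diffeomorphism. Applying the automorphism $\sigma$ gives a trivialisation along $\alpha'$, with corresponding diffeomorphism $T' = \sigma_{J_0} \circ T \circ \tau^{-1}$. The monodromy of $\mathcal{B}(\Sigma)$ around $\RP^1$ is therefore
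\[
(T')^{-1} \circ T = \tau \circ T^{-1} \circ \sigma_{J_0}^{-1} \circ T.
\]
By Lemma \ref{lem:linear} this is isotopic to $\tau$, which is the monodromy of $E_2(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By Proposition \ref{prop:nu}, it remains to find a loop on which $\nu$ is non-zero. Let $B = B' \cup B''$ be the union of two copies of $\RP^2$ along $\RP^1$, and let $\widetilde{B}$ be its connected double cover. By Lemma \ref{lem:monodromy} there is a family $E \to B$ with $E|_{B'} = E_2(\tau)$ and $E|_{B''} = \mathcal{B}(\Sigma)$.

We extend the structure of a Real family from $B'$ to $B$ as follows. The $2$-cell of $B''$ has two lifts to $\widetilde{B}$. Over one of them the family pulls back to $X \times D^2$, and we are given a spin$^c$-structure over $X \times S^1$. It extends over $X \times D^2$, because $H^2(X \times S^1 ; \Z) = H^2(X;\Z)$. We put the conjugate extension over the other lift, and let $I$ exchange the two.

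Let $w = w_2(\delta(E)) \in H^2(B;\Z_2)$. By (\ref{equ:three}) and Proposition \ref{prop:inv}, $\langle w , [B'] \rangle = 1$. By Proposition \ref{prop:blowup}, $\langle w , [B''] \rangle = 0$. The two $2$-cells of $B$ have the same attaching map, so together they define a map $\varphi : S^2 \to B$ with $\varphi_*[S^2] = [B'] + [B'']$ in mod $2$ homology. The Real family $\varphi^*E$ has trivial double cover, so it is an ordinary spin$^c$ family. Its clutching function $\ell$ satisfies
\[
\nu(\ell) = \langle w , [B'] + [B''] \rangle = 1.
\]
Every homomorphism $\Z_3 \to \Z_2$ is zero, so $\ell$ is not in the image of $\pi_1(PU(3))$.
\end{proof}

\begin{remark}
The loop can be described directly. Let $r$ be the monodromy of $\mathcal{B}(\Sigma)$, which is the reflection in the exceptional sphere. The $2$-cell of $\RP^2$ provides an isotopy from $r^2$ to the identity. Lemma \ref{lem:monodromy} provides an isotopy $f_t$ from $\tau$ to $r$. Since $\tau^2 = 1$, the path $f_t^2$ runs from the identity to $r^2$. The loop $\ell$ is the concatenation of these two paths between the identity and $r^2$.
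\end{remark}

\section{Higher homotopy groups}\label{sec:higher}

\subsection{Involutions which are linear over a large skeleton}
In this section we need an involution of the standard $4$-sphere. We take it from the following result, in which $F$ is a Cappell--Shaneson knot.

\begin{theorem}[Kang--Park--Taniguchi \cite{kpt}]\label{thm:kpt}
There is a $2$-knot $F \subset S^4$ such that $\Sigma(F)$ is diffeomorphic to $S^4$ and $d(F) = 3$.
\end{theorem}

Let $\C^2 \subset X$ be an affine chart, with the orientation induced from $X$. Write $c$ for complex conjugation on $\C^2$, on $X$ and on $S^4 = \C^2 \cup \{\infty\}$. Let $G$ be the group of diffeomorphisms of $\C^2$ which are the identity outside the unit ball. The group $\Z_2 = \langle c \rangle$ acts on $G$ by conjugation, and $G \rtimes \Z_2$ acts on both $S^4$ and $X$.

By Theorem \ref{thm:kpt} and the disc theorem, we can identify $\Sigma(F)$ with $S^4$, preserving orientation, so that the covering involution agrees with $c$ outside the unit ball. It then has the form $g_0 c$ with $g_0 \in G$. Let $e_{\pm}(x) = x/3 \pm (1/2,0)$ and define
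\[
G \times G \to G, \qquad g * g' = (e_+ \, g \, e_+^{-1}) \circ (e_- \, g' e_-^{-1}).
\]
The two factors have disjoint supports and $e_{\pm}$ commute with $c$, so this is a $\Z_2$-equivariant homomorphism. Set $g_{N+1} = g_N * g_N$ and let $\tau_N$ be the involution $g_N c$ of $X$. It is the covering involution for the connected sum of $P$ with $2^N$ copies of $F$. By Theorem \ref{thm:miy} and Proposition \ref{prop:inv}, for $N \ge 1$ we have
\begin{equation}\label{equ:tauN}
\delta( E_k(\tau_N) ) = 1 + \frac{1 - 3^{2^N}}{2}(\lambda - 1).
\end{equation}

\begin{lemma}\label{lem:skeleton}
For $N \ge 1$, the involution $\tau_N$ is smoothly isotopic to $c$, and the families $E_N(\tau_N)$ and $E_N(c)$ over $\RP^N$ are isomorphic.
\end{lemma}
\begin{proof}
Each of $e_{\pm}$ is joined to the identity by affine maps which send the unit ball into itself. So $*$ makes the connected space $BG$ an $H$-space, and induces addition on its homotopy groups. In particular $BG$ is simple. Since $c$ lies in the connected group $SO(4)$, it acts trivially on $\pi_0(G)$. The relation $(g_0 c)^2 = 1$ then gives $2[g_0] = 0$ in $\pi_0(G)$. Hence $[g_N] = 2^N [g_0] = 0$, which is the first statement.

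The involution $g_N c$ defines a splitting of $G \rtimes \Z_2 \to \Z_2$, and so a section $y_N$ of the bundle
\[
BG \times_{\Z_2} S^\infty \simeq B(G \rtimes \Z_2) \to \RP^\infty.
\]
The involution $c$ corresponds to the basepoint section, and $y_{N+1}$ is homotopic to the fibrewise product $y_N * y_N$. We show by induction that $y_N$ is homotopic to the basepoint section over $\RP^N$. This is clear for $N = 0$.

Suppose it holds for $N$, and deform $y_N$ to equal the basepoint section over $\RP^N$. Its restriction to the $(N+1)$-cell defines a cellular cochain $o$ on $\RP^\infty$ with local coefficients $\pi_{N+1}(BG)$. This is a cocycle, because $y_N$ is defined over all of $\RP^\infty$. The corresponding cocycle for $y_N * y_N$ is $2o$. The positive degree cohomology of $\Z_2$ with any coefficients is annihilated by $2$, so $2o$ is a coboundary. By obstruction theory, $y_{N+1}$ is homotopic to the basepoint section over $\RP^{N+1}$. This completes the induction. Composing with $B(G \rtimes \Z_2) \to B\Diff(X)$ gives the second statement.
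\end{proof}

\begin{proposition}\label{prop:spaces}
Let $Y$ be a $\Diff(X)$-space with an equivariant continuous map to the space of metrics of positive scalar curvature on $X$. Then $\pi_1(Y,y) \neq 0$ for all $y \in Y$. If $y$ is fixed by $c$, then $\pi_k(Y,y) \neq 0$ for infinitely many $k$.
\end{proposition}
\begin{proof}
Each family $E$ has an associated bundle $Y(E)$ with fibre $Y$, and a section of $Y(E)$ gives a fibrewise metric of positive scalar curvature on $E$. Let $\ell$ be a loop with $\nu(\ell) \neq 0$, and let $E \to S^2$ be its family. A null-homotopy of the loop $\ell \cdot y$ would give a section of $Y(E)$, contrary to Theorem \ref{thm:main1}.

Now let $y$ be fixed by $c$, and suppose that $\pi_k(Y,y) = 0$ for all $k \ge N$, where $N \ge 1$. The point $y$ defines a section of $Y(E_N(c))$. By Lemma \ref{lem:skeleton} we get a section of $Y(E_N(\tau_N))$. In each fibre it takes its value in a translate of the path component of $y$. The obstruction to extending it from $\RP^k$ to $\RP^{k+1}$ therefore lies in a group isomorphic to $\pi_k(Y,y)$. So $Y(E_k(\tau_N))$ has a section for every $k$, and $\delta(E_k(\tau_N)) = 1$ by Proposition \ref{prop:vanish}. This contradicts (\ref{equ:tauN}), since the order of $\lambda - 1$ tends to infinity with $k$.
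\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For (1), apply Proposition \ref{prop:spaces} to $Y = \Diff(X)/\Isom(X)$, mapped onto the orbit of the Fubini--Study metric. The identity coset is fixed by $c$, and its path component is $\Diff_0(X)/PU(3)$.

For (2), suppose that $H^*(\Diff_0(X);\Z_2)$ is finite-dimensional. Regard $\s$ as a lift of the oriented frame bundle, so that no metric is involved. Let $\mathcal{A}$ be the group consisting of the linear lifts to $\s$ of elements of $\Diff_0(X)$ and the anti-linear lifts of elements of $c \Diff_0(X)$. It is an extension of $\Diff_0(X) \rtimes \Z_2$ by $Map(X,S^1) \simeq S^1$. So $\pi_0(\mathcal{A}) = \Z_2$ and $H^*(\mathcal{A};\Z_2)$ is finite-dimensional.

By a theorem of Dwyer--Wilkerson \cite{dw}, these two properties imply that $H^*(B\mathcal{A};\Z_2)$ is a finitely generated algebra. Hence there are only finitely many graded algebra maps $H^*(B\mathcal{A};\Z_2) \to H^*(\RP^\infty;\Z_2)$. By Lemma \ref{lem:skeleton}, for $N \ge 1$ the Real structure of $\tau_N$ is an involution in $\mathcal{A}$. It defines a map $b_N : \RP^\infty \to B\mathcal{A}$. So there are $M \neq N$ for which $b_M$ and $b_N$ agree on mod $2$ cohomology. Lannes \cite[Th\'eor\`eme 3.1.1]{lan} proved that, for a space with mod $2$ cohomology of finite type, homotopy classes of maps from $\RP^\infty$ to its $2$-completion are determined by their effect on mod $2$ cohomology. So $b_M$ and $b_N$ become homotopic in $(B\mathcal{A})^{\wedge}_2$.

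A principal $\mathcal{A}$-bundle determines a Real family, with double cover given by $\mathcal{A} \to \pi_0(\mathcal{A})$. Take a countable CW model for $B\mathcal{A}$. The classes $\delta - 1$ on its finite connected subcomplexes are compatible, so they come from a map $\Delta : B\mathcal{A} \to BSO$. By functoriality of completion, $\Delta \circ b_M$ and $\Delta \circ b_N$ become homotopic in $BSO^{\wedge}_2$. The group $[\RP^k , BSO]$ is a finite $2$-group, so it injects into $[\RP^k , BSO^\wedge_2]$. Hence $\delta(E_k(\tau_M)) = \delta(E_k(\tau_N))$ for every $k$. For large $k$ this contradicts (\ref{equ:tauN}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
Let $\omega$ be the Fubini--Study form and $\mathcal{S}_0$ its path component in $\mathcal{S}$. Moser's argument gives a fibration $\Diff_0(\CP^2) \to \mathcal{S}_0$ with fibre $\Symp(\CP^2,\omega) \cap \Diff_0(\CP^2)$. Gromov \cite{gro} proved that $PU(3) \to \Symp(\CP^2,\omega)$ is a homotopy equivalence. Hence
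\[
\pi_k(\mathcal{S}_0) \cong \pi_k( \Diff_0(\CP^2) / PU(3) ).
\]
This group surjects to $\Z_2$ for $k = 1$ by Theorem \ref{thm:main1}, and is non-zero for infinitely many $k$ by Theorem \ref{thm:main2}. By \cite{gro,tau}, every form in $\mathcal{S}$ is the pullback of $\omega$ by a diffeomorphism. So every path component of $\mathcal{S}$ is homeomorphic to $\mathcal{S}_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
Apply Proposition \ref{prop:spaces} to $Y = \mathcal{R}$. The Fubini--Study metric lies in $\mathcal{R}$ and is fixed by $c$.
\end{proof}

\end{document}
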